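\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype,cite}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cum}{\operatorname{cum}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
\newcommand{\sT}{\mathsf T}
\newcommand{\dd}{\,\mathrm d}

\title{Heisenberg-time trace fluctuations and self-averaging form factors\\ of quantum graphs on random lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

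\begin{document}
\maketitle

\begin{abstract}
We prove that the spectral form factor of certain bounded-degree quantum graphs follows the whole random-matrix curve, including the plateau. The graphs are random $N$-lifts of a fixed base, with independent phases on their edges. The vertex matrices may be deterministic, for example Grover coins. We treat a directed family of bases and a time-reversal symmetric family; their degree and length must exceed constants independent of $N$. For a typical lift, the phase-averaged form factor is asymptotic to that of the circular unitary or orthogonal ensemble, uniformly for $1\ll t\leq N\log N$ and without smoothing in time. In the unitary case the error decays like a prescribed power of the distance from $t$ to the origin and the Heisenberg time. Squared traces self-average over every growing window in this range. Joint trace moments and moments of microscopic linear statistics are universal up to a prescribed order. The proof bounds the Fourier coefficients of the eigenvalue law by one positive trace on a Fock space, which is estimated by removing the sheets of the lift one at a time.
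\end{abstract}

\section{Introduction and main results}\label{sec:main}

Does the form factor of a large graph of bounded degree follow the random-matrix prediction at every time, up to the Heisenberg time and beyond it? We answer this question for two families of quantum graphs built on random lifts of a fixed base.

Nagata and Suzuki \cite{NS} proved a linear ramp for Grover walks on random $N$-lifts, and showed that time averaging recovers it from one sample. They compare cycle counts with Poisson variables, which is possible at times up to $(1-\varepsilon)\log_{d-1}N$. The prediction for chaotic quantum graphs \cite{KS,Tanner} concerns times of order $N$. There, pairs of distinct orbits contribute at leading order, and the predicted curve changes its analytic form at the Heisenberg time.

Theorem~\ref{thm:ff} establishes this curve at individual times, in the unitary and orthogonal classes. Theorem~\ref{thm:lln} proves self-averaging along all of it, and Theorem~\ref{thm:moments} treats higher moments. To our knowledge, the form factor at single times of Heisenberg order has not previously been determined rigorously for a chaotic quantum graph ensemble of bounded degree. Our walks carry edge phases and have no back-scattering, so the particular walk of \cite{NS} is not among them.

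\paragraph{Main contributions.}
All three theorems follow from Theorem~\ref{thm:decay}, which gives polynomial decay of the Fourier coefficients of the eigenvalue law relative to the circular ensemble. Its proof has two parts. Proposition~\ref{prop:trace} bounds a sum of non-negative terms, one for each representation in a Fock space, by almost the size of its trivial term. Lemma~\ref{lem:mult} shows that a large representation occurs in that space far more often than the trivial one. Each of its occurrences must therefore contribute very little.

\subsection{Model and observables}

Fix a width $w\geq3$ and work on $\C^w\otimes\C^N$. A basis vector is called a \emph{leg}; it has a \emph{class} $e\in[w]$ and a \emph{sheet} $a\in[N]$. An \emph{edge layer} is a matrix $\Theta\Pi$. Here $\Pi$ permutes the legs of each class by an independent uniform permutation, and $\Theta$ is diagonal with independent uniform phases. A \emph{vertex layer} acts on the $w$ legs of each sheet by a coin in $U(w)$. We consider two choices.
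\begin{itemize}
\item[(F)] All coins equal a fixed $\sigma_w\in U(w)$ which is \emph{indecomposable}: the bipartite graph of its non-zero entries is connected. The Grover coin $(2/w)\ind\ind^*-I$ and the Fourier coin are examples.
\item[(H)] The coins are independent and Haar distributed.
\end{itemize}
A \emph{ladder} of width $w$ and length $m$ is the product
\begin{equation}\label{eq:ladder}
 W=E_mS_m\cdots E_1S_1E_0
\end{equation}
of independent edge layers $E_i$ and vertex layers $S_i$. It is the transmission matrix of a random lift of a path with $m$ vertices, $w$-fold edges, and $w$ half-edges at each end. When two half-edges are joined, their permutations and phases combine into one uniform permutation and one uniform phase.

\emph{The ring, $\beta=2$.} Join the two ends of a ladder of width $d$. The base is a directed $m$-cycle with $d$-fold arcs. Put $D=dN$ and $U=W$.

\emph{The dumbbell, $\beta=1$.} Now let waves travel in both directions, with the same phase on an edge and the symmetric scattering matrix $\left(\begin{smallmatrix}0&\sigma^{\sT}\\ \sigma&0\end{smallmatrix}\right)$ at a vertex with coin $\sigma$. Take a ladder $W_0$ of width $2d$. At each of its ends, join the first $d$ half-edges to the last $d$ through a ladder of width $d$. All three ladders are independent and have length $m$. The result is an undirected, time-reversal symmetric quantum graph. Put $D=2dN$ and
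\begin{equation}\label{eq:dumbbell}
 U=\begin{pmatrix}0&W_1\\ W_1^{\sT}&0\end{pmatrix}W_0^{\sT}
   \begin{pmatrix}0&W_2^{\sT}\\ W_2&0\end{pmatrix}W_0 .
\end{equation}

In both cases $U\in U(D)$ describes one round trip. If $\mathcal U$ is the one-step bond-scattering matrix, and $\ell=m$ for the ring or $\ell=4m$ for the dumbbell, then $\Tr\mathcal U^{\ell t}=\ell\Tr U^t$. Its other positive powers have trace zero.

Let $G$ denote the lift, and let $\E_G$ be expectation given $G$. In case (F), this averages the phases only. It then equals the wave-number average for any one metric graph on $G$ with rationally independent edge lengths \cite{BG}. Write
\[
 p_t=\Tr U^t,\qquad K_G(t)=\E_G[|p_t|^2].
\]
Since $\E_G[p_t]=0$ for $t\neq0$, this is the connected form factor.

We write $\E_\beta$, $\Cov_\beta$, $\langle\cdot,\cdot\rangle_\beta$ and $\|\cdot\|_\beta$ for the mean, covariance, $L^2$ inner product and $L^2$ norm in the circular ensemble of dimension $D$. This is the CUE for $\beta=2$ and the COE for $\beta=1$. Put $K_\beta(t)=\E_\beta[|p_t|^2]$. It is classical that $K_2(t)=\min(t,D)$, that $K_1(t)$ is comparable to $\min(t,D)$, and that, as $t/D\to\tau>0$,
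\[
 \frac{K_1(t)}D\longrightarrow
 \begin{cases}2\tau-\tau\log(1+2\tau),&\tau\leq1,\\[2pt]
 2-\tau\log\dfrac{2\tau+1}{2\tau-1},&\tau\geq1.\end{cases}
\]
The Heisenberg time is $t=D$.

A statement holds \emph{for large bases} if it holds whenever $d\geq d_0$ and $m\geq m_0$, in both cases (F) and (H). The threshold $d_0$ depends only on the parameters $r,\gamma$ appearing in the statement, and is absolute if there are none. We have $m_0=1$ in case (H), and $m_0$ depends only on the coins in case (F). The base stays fixed as $N\to\infty$.

\subsection{The form factor at individual times}

\begin{theorem}[Ramp and plateau]\label{thm:ff}
The following hold for large bases.
\begin{itemize}
\item[(i)] For $\beta\in\{1,2\}$ and every sequence $t_N\to\infty$ with $t_N\leq N\log N$,
\[
 \max_{t_N\leq t\leq N\log N}\left|\frac{K_G(t)}{K_\beta(t)}-1\right|\longrightarrow0
 \quad\text{in }L^2 .
\]
\item[(ii)] Let $\beta=2$ and fix $\gamma\geq1$. There are functions $\Xi_N$ of the lift, with $\E[\Xi_N^2]$ bounded in $N$, such that for all $1\leq t\leq N\log N$,
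\[
 |K_G(t)-\min(t,D)|\leq\frac{\Xi_N}{\min(t,\,|t-D|+1)^{\gamma}} .
\]
\end{itemize}
\end{theorem}

Thus almost all lifts have the predicted form factor simultaneously at all times in the range. For $\beta=1$, the conclusion contains the sum of all off-diagonal corrections to the ramp \cite{SR,MHBHA}.

\subsection{Time averaging and higher moments}

\begin{theorem}[Self-averaging through the Heisenberg time]\label{thm:lln}
For large bases and $\beta\in\{1,2\}$, let $t=t_N\geq1$ and $M=M_N\to\infty$ satisfy $t+M\leq N\log N$. Then
\[
 \frac1M\sum_{h=0}^{M-1}\frac{|p_{t+h}|^2}{K_\beta(t+h)}\longrightarrow1\quad\text{in }L^2 .
\]
\end{theorem}

Here all terms come from a single matrix $U$, and $M$ may grow arbitrarily slowly.

For a function $f$ with $\widehat f(\tau)=\int f(x)e^{-2\pi i\tau x}\dd x$ in $C_c^\infty(\mathbb R)$, define the microscopic linear statistic of the eigenphases $\theta_j$ by
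\begin{equation}\label{eq:linear}
 X(f)=\sum_{j=1}^D\sum_{l\in\mathbb Z}f\Bigl(\frac{D(\theta_j+2\pi l)}{2\pi}\Bigr)
 =\frac1D\sum_{t\in\mathbb Z}\widehat f(t/D)\,p_t .
\end{equation}
The support of $\widehat f$ may be arbitrarily large.

\begin{theorem}[Trace moments and local statistics]\label{thm:moments}
Fix $r\geq1$. For large bases and $\beta\in\{1,2\}$, the following holds. Let each of $X_1,\dots,X_r$ be either a statistic $X(f)$, or a normalised trace $p_t/\sqrt{K_\beta(|t|)}$ with $|t|\to\infty$ and $|t|\leq N\log N$. Then
\[
 \E_G[X_1\cdots X_r]-\E_\beta[X_1\cdots X_r]\longrightarrow0\quad\text{in }L^2 .
\]
In particular, up to order $r$, the normalised traces at distinct positive times have asymptotically the moments of independent standard complex Gaussians, and the $X(f)$ have those of the $\mathrm{Sine}_\beta$ process.
\end{theorem}

\subsection{Fourier coefficients of the eigenvalue law}

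A \emph{signature} is a non-increasing vector $\lambda\in\mathbb Z^D$. Put $|\lambda|=\sum_i|\lambda_i|$. Let $\cP_r$ consist of the signatures with at most $r$ entries above $r$ and at most $r$ entries below $-r$. Let $\Phi_\lambda$ be the Jack polynomial with parameter $2/\beta$, normalised so that $\|\Phi_\lambda\|_\beta=1$. For $\beta=2$ it is the irreducible character $\chi_\lambda$ of $U(D)$. Define
\[
 \varphi_\lambda(G)=\E_G[\Phi_\lambda(U)].
\]
The corresponding circular-ensemble average is zero for every $\lambda\neq0$.

\begin{theorem}[Decay of Fourier coefficients]\label{thm:decay}
Fix $r,\gamma\geq1$. For large bases and $\beta\in\{1,2\}$, there is $C<\infty$ such that, for all large $N$,
\[
 \E[|\varphi_\lambda(G)|^2]\leq C|\lambda|^{-\gamma}
 \qquad\text{whenever }\lambda\in\cP_r,\quad 0<|\lambda|\leq N(\log N)^2 .
\]
\end{theorem}

\subsection{Outline of the proof}

The second moment of $\varphi_\lambda$ is an average over two walks on the same lift with independent phases. We let this pair act on a Fock space with $k$ bosonic and $k$ fermionic copies of each walk and of its conjugate. At particle number at most $L$, the trivial representation occurs about $L^{4k^2}$ times.

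The trace norm of the averaged action is at most $\Tr(\cS A^{\otimes N})$, where $\cS$ averages the covering permutations and $A\geq0$ acts on one sheet. Removing the last of $a$ sheets changes this trace by a factor controlled by partial traces of $A$. The factor is essentially $1+(4k^2+1)/a$, once the sheets are put in a suitable order. Multiplying gives a bound $L^{4k^2+2}$.

A representation indexed by $\lambda\in\cP_r$ occurs at least $|\lambda|^{4k^2+2k-O(r^2)}$ times when $L$ is comparable to $|\lambda|$. Taking $k$ large proves Theorem~\ref{thm:decay} for the ring. For the dumbbell, the central ladder supplies the decay and the two outer ladders cost only a fixed power of $|\lambda|$.

\subsection{Relation to earlier work}

\paragraph{Quantum graphs and periodic orbits.}
Kottos and Smilansky \cite{KS} proposed quantum graphs as a model of random-matrix universality. Tanner \cite{Tanner} formulated the prediction for a fixed unitary matrix multiplied by random phases, and Severini and Tanner \cite{ST} studied it on regular digraphs assembled from permutations and a coin. Orbit expansions \cite{SR,BSW,MHBHA} and supersymmetric saddle-point calculations \cite{GA,PW} derive the prediction without rigorous error bounds.

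\paragraph{Rigorous form factors.}
Besides the logarithmic-time theorems of \cite{NS}, the closest results are those of Maltsev and Osman \cite{MO}. They obtain mesoscopic variances on polynomial scales for random regular graphs with equi-transmitting vertices, and for complete graphs with Haar vertex matrices. For Wigner matrices, Cipolloni, Erd\H os and Schr\"oder \cite{CES} reach a power of the dimension below the Heisenberg time. For dual-unitary circuits, Bertini, Kos and Prosen \cite{BKP} obtain the ramp at fixed times in the large-volume limit.

\paragraph{Local statistics of sparse graphs.}
Bulk universality for adjacency matrices of random regular graphs of fixed degree was proved in \cite{HHW,OAI}, and a local law for random lifts in \cite{HX}. Convergence near one energy does not determine the form factor at one time. The latter also sums correlations between all pairs of distant energies, with a total permitted error of $o(D)$. We use no local law.

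\paragraph{Representation-theoretic methods.}
Bounding the distance from Haar measure by Fourier coefficients goes back to Diaconis and Shahshahani \cite{DS81}; see Porod \cite{Porod} for compact Lie groups. Ratios of determinants are treated as Fock-space characters by Conrey, Farmer and Zirnbauer \cite{CFZ}. Averages over graph covers are written as projections onto symmetric tensors in \cite{Huang}. Lemma~\ref{lem:smooth} is a standard smoothing argument of the kind in \cite{RS}, and Lemma~\ref{lem:cum} follows Soshnikov \cite{Sosh}.

\paragraph{Conventions.}
The symbols $\|\cdot\|$ and $\|\cdot\|_1$ denote the operator and trace norms. Constants $c,C>0$ may depend on $k,r,\gamma$, the widths and the coins, but not on $N$. We take $N$ large in terms of these parameters.

\paragraph{Organisation.}
Section~\ref{sec:rep} introduces the Fock space, and Section~\ref{sec:trace} proves the trace bound. Sections~\ref{sec:mult} and~\ref{sec:orth} prove Theorem~\ref{thm:decay} in the two symmetry classes. Section~\ref{sec:transfer} deduces the other theorems, and Section~\ref{sec:concl} discusses their meaning and limits.

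\section{Spectral representation and notation}\label{sec:rep}

\subsection{The Fourier basis}

Our reference for symmetric functions is \cite[Chapters I, VI.10 and VII.3]{Mac}. Let $P_\lambda$ be the monic Jack polynomial with parameter $2/\beta$, extended to signatures by $P_{\lambda+(1,\dots,1)}=\det\cdot P_\lambda$. It equals the monomial symmetric function indexed by $\lambda$ plus a non-negative combination of those lower in dominance order. These polynomials are orthogonal for $\E_\beta$, and $\Phi_\lambda=P_\lambda/\|P_\lambda\|_\beta$. On the unit circle, $\overline{P_\lambda}=P_{\lambda^*}$, where $\lambda^*=(-\lambda_D,\dots,-\lambda_1)$.

\begin{lemma}[Fourier support of trace products]\label{lem:support}
The product $p_{t_1}\cdots p_{t_r}$ is a linear combination of the $\Phi_\lambda$ with $\lambda\in\cP_{3r}$ and $|\lambda|\leq\sum_i|t_i|$.
\end{lemma}
\begin{proof}
Let $e_b$, $h_b$ and $g_b$ be the coefficients of $u^b$ in $\det(1+uU)$, $\det(1-uU)^{-1}$ and $\det(1-uU)^{-\beta/2}$. By the Pieri rules, multiplying $P_\lambda$ by $e_b$ adds a vertical strip of size $b$, and multiplying by $g_b$ adds a horizontal one. Either operation maps $\cP_j$ into $\cP_{j+1}$ and increases $|\lambda|$ by at most $b$. For $t>0$ we have $p_t=\sum_b(-1)^{b-1}b\,e_bh_{t-b}$, and $h_b$ is a sum of products of at most two $g$'s. Negative $t$ are handled by conjugation. Start from $\cP_0=\{0\}$ and iterate.
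\end{proof}

For partitions $\xi,\zeta$, write $[\xi,\zeta]$ for the signature $(\xi_1,\xi_2,\dots,0,\dots,0,\dots,-\zeta_2,-\zeta_1)$. Given $\lambda\in\cP_r$, let $\nu_i$ be the point of $[-r,r]$ nearest to $\lambda_i$. Then
\begin{equation}\label{eq:split}
 \lambda=\mu+\nu,\qquad \mu=[\mu^+,\mu^-],\qquad \nu=[\nu^+,\nu^-],\qquad |\lambda|=|\mu|+|\nu| .
\end{equation}
The partitions $\mu^\pm$ have at most $r$ rows, and the $\nu^\pm$ have at most $r$ columns.

\subsection{Two walks on one Fock space}

Fix $k\geq1$. For a finite set $I$ of legs, put
\[
 \cH_I=\operatorname{Sym}(\C^I\otimes\C^{4k})\otimes\Lambda(\C^I\otimes\C^{4k}),
\]
with the usual Fock inner product. The \emph{level} $\sN$ is the total degree. The \emph{parity} is the exterior degree modulo two.

For contractions $X,X'$ on $\C^I$, let $\Gamma(X,X')$ be the operator induced on both factors by
\[
 (X\oplus\overline X\oplus X'\oplus\overline{X'})\otimes I_k .
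\]
It is a contraction and preserves level and parity. With
\[
 R(X)=\frac{\det(1+X)^k}{\det(1-X)^k},
\]
its trace at $(uX,uX')$, $0\leq u<1$, is $|R(uX)|^2|R(uX')|^2$.

For disjoint $I,J$, multiplication identifies $\cH_I\otimes\cH_J$ with $\cH_{I\cup J}$, and direct sums of matrices become tensor products. A permutation exchanging two sets of legs acts by
\begin{equation}\label{eq:swap}
 x\otimes y\longmapsto\pm\,y\otimes x,
\end{equation}
where the sign is negative exactly when $x$ and $y$ are both odd.

Let $W,W'$ be ladders of width $w$ with the same permutations, and with independent phases and coins. Define
\[
 \sM=\E[\Gamma(W,W')],\qquad \cS_N=\E[\Gamma(\Pi,\Pi)] .
\]
These act on $\cH_{[w]}^{\otimes N}$, with one tensor factor for each sheet. The operator $\cS_N$ is an orthogonal projection.

\begin{lemma}[Smoothing by phases]\label{lem:smooth}
Let $\sigma\in U(w)$ be indecomposable, and let $\omega_1$ be the law of $\Theta_1\sigma^*\Theta_2\sigma\Theta_3$, with independent uniform diagonal unitaries $\Theta_i$. For large $p$, the convolution power $\omega_1^{*p}$ has a bounded density with respect to Haar measure. This density tends uniformly to one as $p\to\infty$.
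\end{lemma}
\begin{proof}
Let $\mathbb T_1$ be the diagonal torus and $\mathbb T_2=\sigma^*\mathbb T_1\sigma$. The complexified Lie algebra generated by these tori is invariant under $\mathbb T_1$. It therefore contains the matrix unit in position $(i,j)$ whenever $\overline{\sigma_{li}}\sigma_{lj}\neq0$ for some $l$. By indecomposability it contains all matrices.

The conjugates of the two tangent spaces by words in $\mathbb T_1\cup\mathbb T_2$ span an ideal of the generated algebra which contains its generators. Hence finitely many such conjugates span $\mathfrak u(w)$. Choose a product whose partial products pass through the corresponding words. At that point the multiplication map $\Psi:(\mathbb T_1\times\mathbb T_2)^l\to U(w)$ has surjective differential.

The function $\det(\mathrm d\Psi\,\mathrm d\Psi^*)$ is thus a non-zero trigonometric polynomial. It is at most $\varepsilon$ on a set of measure at most $C\varepsilon^c$. By the implicit function theorem, the complement is covered by $O(\varepsilon^{-C})$ charts, each with image density $O(\varepsilon^{-C})$. So
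\[
 \mathbb P(\Psi\in B)\leq C\varepsilon^c+C\varepsilon^{-C}\operatorname{Haar}(B)
\]
for every Borel set $B$. Optimising gives the bound $C\operatorname{Haar}(B)^{c'}$, so $\omega_1^{*l}$ has a density in $L^{1+c''}$. By Young's inequality, a further power has a density $f\in L^2$.

Convolution by $f$ is compact. Its norm $\theta$ on functions of mean zero is less than one, because a set of positive measure has a difference set that generates the connected group. Therefore $\|f^{*(j+2)}-1\|_\infty\leq\|f\|_{L^2}^2\theta^j$. Further convolutions do not increase this norm.
\end{proof}

\begin{proposition}[Reduction to one sheet]\label{prop:reduce}
There are $m_0$, independent of $k$, and a probability measure $\omega$ on $U(w)^2$ with Haar density at most $1+w^{-2}$, with the following properties. The operator $A=\int\Gamma\dd\omega$ on $\cH_{[w]}$ is positive semidefinite, and for all $m\geq m_0$ and $L\geq0$,
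\begin{equation}\label{eq:reduce}
 \|\sM\ind_{\{\sN\leq L\}}\|_1\leq Z_L:=\Tr\bigl(\cS_NA^{\otimes N}\ind_{\{\sN\leq L\}}\bigr).
\end{equation}
In case \textup{(H)}, $m_0=1$.
\end{proposition}
\begin{proof}
Restrict all operators to the finite-dimensional space $\{\sN\leq L\}$. Let $\mathcal T$ be the projection onto vectors fixed by all pairs of diagonal unitaries. It commutes with $\cS_N$, and an edge layer averages to the projection $\mathcal E=\cS_N\mathcal T$.

In case (H), let $\omega$ be Haar measure, so that $A$ is a projection. Then $\sM=(\mathcal EA^{\otimes N}\mathcal E)^m$ is a power of a positive contraction. Its trace is at most $\Tr(\mathcal EA^{\otimes N})\leq Z_L$.

In case (F), let $S$ be the vertex layer and $Q=\mathcal E\Gamma(S,S)\mathcal E$. Then $\sM=Q^m$. Since $\mathcal E\leq\mathcal T$,
\[
 Q^*Q\leq\cS_NX\cS_N,\qquad X=\mathcal T\,\Gamma(S,S)^*\,\mathcal T\,\Gamma(S,S)\,\mathcal T\geq0 .
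\]
For $m\geq2p$, H\"older's inequality for Schatten norms and $\|Q\|\leq1$ give
\[
 \|\sM\|_1\leq\Tr(Q^*Q)^p\leq\Tr(\cS_NX\cS_N)^p\leq\Tr(\cS_NX^p).
\]
The last step is Jensen's inequality in an eigenbasis of $\cS_NX\cS_N$ on the range of $\cS_N$. Finally, $X^p=A^{\otimes N}$ for $\omega=\omega_1^{*p}\otimes\omega_1^{*p}$, and this $A$ is a power of a positive operator. Choose $p$ by Lemma~\ref{lem:smooth} and put $m_0=2p$.
\end{proof}

\section{Partial traces and removal of sheets}\label{sec:trace}

Put $\kappa=4k^2+1$. Throughout this section, $w\geq w_0(k)\geq13k^2$.

\subsection{Closing legs of one sheet}

For $J\subset[w]$, let $\Tr_J$ be the ordinary partial trace over the second factor of $\cH_{[w]\setminus J}\otimes\cH_J$. Let $\Tr_J^+$ be the same sum, restricted to even basis vectors of $\cH_J$. Both maps preserve positivity. Write $A_y=A\ind_{\{\sN\leq y\}}$.

\begin{lemma}[Partial-trace bounds]\label{lem:partial}
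For all $y\geq1$,
\begin{align}
 \|\Tr_JA_y\|&\leq C &&\text{if }|J|<w-k^2,\label{eq:pt1}\\
 \|\Tr_JA_y\|&\leq Cy^{2k^2} &&\text{for every }J,\label{eq:pt2}\\
 \|\Tr_J^+A_y\|&\leq1+\kappa/w &&\text{if }|J|=1 .\label{eq:pt3}
\end{align}
\end{lemma}
\begin{proof}
Let $X$ be a block matrix with $\|X\|<1$, whose second block contains the modes to be traced out. Its Schur complements
\[
 X^\pm=X_{11}\pm X_{12}(1\mp X_{22})^{-1}X_{21}
\]
are contractions. Indeed, if $z=\pm(1\mp X_{22})^{-1}X_{21}x$, then $X(x,z)=(X^\pm x,\pm z)$.

Integrating the Bargmann kernel $\exp(\bar z^{\sT}Xz')$ over the traced variables shows that the partial trace of $\operatorname{Sym}(X)$ is
\[
 \det(1-X_{22})^{-1}\operatorname{Sym}(X^+).
\]
Summing minors shows that the partial trace of $\Lambda(X)$ is $\det(1+X_{22})\Lambda(X^-)$. If odd traced vectors are counted with a minus sign, it is $\det(1-X_{22})\Lambda(X^+)$ instead.

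Consequently, for unitary $V,V'$ and $0<u<1$,
\begin{equation}\label{eq:closed}
 \|\Tr_J\Gamma(uV,uV')\|\leq|R(uV_{JJ})|^2|R(uV'_{JJ})|^2 .
\end{equation}
In the signed partial trace the determinants cancel, so its norm is at most one. We combine these bounds with
\[
 0\leq A_y\leq u^{-y}u^{\sN}A=u^{-y}\int\Gamma(uV,uV')\dd\omega .
\]

Let $j=|J|$. Cauchy's identity and Schur orthogonality give
\begin{equation}\label{eq:negmom}
 \int_{U(w)}|\det(1-uV_{JJ})|^{-2k}\dd V
 =\sum_\xi u^{2|\xi|}s_\xi(1^k)^2\,\frac{s_\xi(1^j)}{s_\xi(1^w)},
\end{equation}
where $\xi$ ranges over partitions with at most $k$ rows and $s_\xi$ is the Schur function. We have $\sum_{|\xi|=n}s_\xi(1^k)^2=\binom{n+k^2-1}{n}$. The ratio in \eqref{eq:negmom} is at most one, so the sum is at most $(1-u^2)^{-k^2}$. Taking $u=1-1/(2y)$ proves \eqref{eq:pt2}.

By the content formula, keeping only the first row, the ratio is at most $C\xi_1^{-(w-j)}$ for $\xi\neq0$. Also $\xi_1\geq|\xi|/k$. The series therefore converges at $u=1$ when $w-j>k^2$. Letting $u\uparrow1$ proves \eqref{eq:pt1}.

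For $|J|=1$, write $v=V_{JJ}$ and $R(v)=\sum_nc_nv^n$. Here $c_0=1$, $c_1=2k$ and $c_n\leq C_kn^{k-1}$. The Haar mean of $|v|^{2n}$ is $\binom{n+w-1}{n}^{-1}$, and $v$ is rotation invariant. Hence
\[
 \int_{U(w)}|R(uv)|^2\dd V\leq1+\frac{4k^2}w+O_k(w^{-2}).
\]
Now $\Tr_J^+$ is the mean of the ordinary and signed partial traces. Letting $u\uparrow1$,
\[
 \|\Tr_J^+A_y\|\leq\frac12+\frac{1+w^{-2}}2\Bigl(1+\frac{4k^2}w+O_k(w^{-2})\Bigr)^2 .
\]
This is at most $1+\kappa/w$ for $w\geq w_0(k)$.
\end{proof}

\subsection{Removing one sheet}

For positive semidefinite, finite-rank, parity-preserving operators $B_1,\dots,B_a$ on $\cH_{[w]}$, put
\[
 Z(B_1,\dots,B_a)=\Tr\bigl(\cS_a\,B_1\otimes\cdots\otimes B_a\bigr).
\]
The empty expression equals one. This quantity is non-negative and additive in each argument. It is also symmetric, because $\cS_a$ absorbs any permutation of whole sheets. Let $b_J(B)$ be the norm of the restriction of $\Tr_JB$ to even vectors.

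\begin{lemma}[Sheet recursion]\label{lem:recursion}
For $a\geq1$,
\begin{equation}\label{eq:recursion}
 Z(B_1,\dots,B_a)\leq Z(B_1,\dots,B_{a-1})\sum_{J\subset[w]}a^{-|J|}(1-a^{-1})^{w-|J|}\,b_J(B_a).
\end{equation}
\end{lemma}
\begin{proof}
For $a=1$ both sides equal $\Tr B_1$. Let $a\geq2$. A uniform permutation of $[a]$ has the law of $\pi_1\tau\pi_2$. Here the three factors are independent, $\pi_1,\pi_2$ are uniform permutations of $[a-1]$, and $\tau$ is the identity with probability $1/a$ and the transposition $(a-1\ a)$ otherwise.

Apply this in each class, and let $J$ be the set of classes in which $\tau$ is the identity. Put
\[
 Y=\cS_{a-1}(B_1\otimes\cdots\otimes B_{a-1})\cS_{a-1}\geq0 .
\]
Then the left side of \eqref{eq:recursion} is the mean over $J$ of $\Tr(\tau_J(Y\otimes B_a))$. The operator $\tau_J$ exchanges the legs of sheets $a-1$ and $a$ in the classes outside $J$.

Order the legs in four groups: all legs not listed next; the exchanged legs of sheet $a-1$; the exchanged legs of sheet $a$; and the remaining legs of sheet $a$. The operators $Y$, $\tau_J$ and $B_a$ act on the first two, middle two and last two groups. Tracing out the fourth group replaces $B_a$ by $B=\Tr_JB_a\geq0$, which preserves parity.

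By \eqref{eq:swap}, tracing out the third group leaves $\mathsf PB$ on the second, where $\mathsf P$ is $+1$ on even vectors and $-1$ on odd vectors. Since $\mathsf PB\leq b_J(B_a)I$ and $Y\geq0$,
\[
 \Tr(\tau_J(Y\otimes B_a))\leq b_J(B_a)\Tr Y=b_J(B_a)Z(B_1,\dots,B_{a-1}). \qedhere
\]
\end{proof}

\subsection{The trace bound}

\begin{proposition}[Trace-norm estimate]\label{prop:trace}
For $w\geq w_0(k)$, $m\geq m_0$ and $1\leq L\leq N(\log N)^3$,
\[
 \|\sM\ind_{\{\sN\leq L\}}\|_1\leq CL^{4k^2+2}.
\]
\end{proposition}
\begin{proof}
We bound $Z_L$ in \eqref{eq:reduce}. Put $T=\max(1,L/N)$. The operator $A$ is the sum of its restrictions to each level and parity. Thus $Z_L$ is a sum of non-negative weights, indexed by assignments of a level $l_a$ and a parity to each sheet $a$, with $\sum_al_a\leq L$. The weights are symmetric in the sheets.

\emph{The number of odd sheets.}
Use the product basis formed from monomials on individual legs. If two legs of one class carry the same odd monomial, their transposition negates the basis vector, so $\cS_N$ annihilates it. A leg has at most $CT^{4k}$ monomials of level at most $4T$. At most $N/4$ legs have level above $4T$. A basis vector that is not annihilated therefore has at most $CT^{4k}+N/4\leq N/2$ odd legs.

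Every odd sheet contains an odd leg. Hence
\begin{equation}\label{eq:oddsum}
 Z_L=\sum_{j\leq N/2}\binom Nj Z^{(j)},
\end{equation}
where $Z^{(j)}$ is the total weight of assignments whose odd sheets are exactly the last $j$.

\emph{Levels of the early sheets.}
If $Z^{(j)}>0$, normalise its weights to a probability measure. The levels $l_1,\dots,l_{N-j}$ are exchangeable, and each has mean at most $2L/N\leq2T$. Put
\[
 a_0=\lfloor N/(8L)\rfloor,\qquad y_a=16Ta^2 .
\]
By Markov's inequality, the probability that $l_a\geq1$ for some $a\leq a_0$ is at most $1/4$. The probability that $l_a>y_a$ for some $a\leq N-j$ is also at most $1/4$. For $a>N/2$, the bound $l_a\leq L\leq y_a$ is automatic.

It follows that $Z^{(j)}\leq2Z(B_1,\dots,B_N)$, where
\[
 B_a=\begin{cases}
 \text{the projection onto level zero},&a\leq a_0,\\
 \text{the even part of }A_{y_a},&a_0<a\leq N-j,\\
 \text{the odd part of }A_{y_a},&a>N-j .
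 \end{cases}
\]

\emph{The recursion factors.}
For $a\leq a_0$, every $b_J$ equals one, and so does the factor in \eqref{eq:recursion}.

For an even sheet, $b_\varnothing\leq1$. If both the sheet and its untraced legs are even, then so are its traced legs. Hence \eqref{eq:pt3} gives $b_J\leq1+\kappa/w$ when $|J|=1$. By \eqref{eq:pt1}, the sets with $2\leq|J|<w-k^2$ contribute $O(a^{-2})$. By \eqref{eq:pt2}, the remaining sets contribute at most
\[
 Ca^{-(w-k^2)}(Ta^2)^{2k^2}\leq C(T^{1/4}/a)^{8k^2}.
\]
So the factor is at most $1+\kappa/a+Ca^{-2}+C(T^{1/4}/a)^{8k^2}$. The product of these bounds over $a_0<a\leq N$ is at most
\[
 C\Bigl(\frac N{a_0+1}\Bigr)^{\kappa}e^{CT^{1/4}}\leq CL^{\kappa+1}.
\]
In the last step, either $T=1$, or $L>N$ and $T^{1/4}\leq(\log N)^{3/4}$.

For an odd sheet, $b_\varnothing=0$. As $a>N/2$, its factor is at most $C/a$.

Lemma~\ref{lem:recursion} now gives $Z^{(j)}\leq CL^{\kappa+1}C^j(N-j)!/N!$. Substitution in \eqref{eq:oddsum} yields
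\[
 Z_L\leq CL^{\kappa+1}\sum_j\frac{C^j}{j!}\leq CL^{4k^2+2}. \qedhere
\]
\end{proof}

\section{Multiplicities and the unitary class}\label{sec:mult}

In this section $D=wN$, and $V_\lambda$ is the irreducible representation of $U(D)$ with signature $\lambda$, with action $\pi_\lambda$. As a representation of $U(D)^2$, the Fock space is the outer tensor square of the one-walk space
\[
 \cH^{(1)}=\operatorname{Sym}(F)\otimes\Lambda(F),\qquad F=(\C^D\oplus\overline{\C^D})\otimes\C^k .
\]

\begin{lemma}[Multiplicity bound]\label{lem:mult}
Let $k>r\geq1$. Suppose that $\lambda\in\cP_r$, $\sum_i\lambda_i=0$, and $1\leq n=|\lambda|\leq2N(\log N)^2$. Then $V_\lambda$ occurs at least
\[
 c\,n^{2k^2+k-r-r^2-1}
\]
times in the part of $\cH^{(1)}$ of level at most $9kn$.
\end{lemma}
\begin{proof}
Use the splitting \eqref{eq:split}. Since $V_\lambda\subset V_\mu\otimes V_\nu$, it suffices to multiply the multiplicity of $V_\mu$ in $\operatorname{Sym}(F)$ by that of $V_\nu$ in $\Lambda(F)$.

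We use Koike's formula \cite{Koike}. If the partitions $\xi,\zeta$ have at most $D$ rows in total, then
\begin{equation}\label{eq:koike}
 s_\xi(U)s_\zeta(\overline U)=\sum_{\eta,\xi_0,\zeta_0}c^{\xi}_{\eta\xi_0}c^{\zeta}_{\eta\zeta_0}\,\chi_{[\xi_0,\zeta_0]}(U),
\end{equation}
with Littlewood--Richardson coefficients. We also use Weyl's dimension formula, which gives
\begin{equation}\label{eq:weyl}
 s_\xi(1^k)\geq c(1+|\xi|)^{k-r}\quad\text{if $\xi$ has at most $r$ rows.}
\end{equation}

\emph{The symmetric factor.}
By Cauchy's identity and \eqref{eq:koike}, the coefficient of $\chi_\mu$ in $|\det(1-uU)|^{-2k}$ is
\begin{equation}\label{eq:stable}
 u^{|\mu|}(1-u^2)^{-k^2}s_{\mu^+}(1^k)s_{\mu^-}(1^k).
\end{equation}
Sum its coefficients up to degree $|\mu|+2n\leq3n$. By \eqref{eq:weyl}, $V_\mu$ occurs at least $cn^{k^2}(1+|\mu|)^{k-r}$ times at those levels.

\emph{The exterior factor when $3n\leq D$.}
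Up to degree $D$, the dual Cauchy identity and \eqref{eq:koike} give the same expression \eqref{eq:stable} for $\chi_\nu$, with $\mu^\pm$ replaced by the transposes of $\nu^\pm$. So $V_\nu$ occurs at least $cn^{k^2}(1+|\nu|)^{k-r}$ times at level at most $3n$. The product of the two multiplicities is at least $cn^{2k^2+k-r}$.

\emph{The exterior factor when $3n>D$.}
The whole of $\Lambda(F)$ has level at most $2kD\leq6kn$. Its character is $\det(U)^{-k}\det(1+U)^{2k}$. By the dual Cauchy identity, the multiplicity of $V_\nu$ is
\[
 \prod_{1\leq i<j\leq2k}\frac{x_i-x_j+j-i}{j-i},\qquad x_j=\#\{i:\nu_i\geq j-k\}.
\]
The first $k-r$ of the $x_j$ equal $D$, and the last $k-r$ vanish. Pairs from these two groups contribute at least $cD^{(k-r)^2}$. Pairing one of the $2r$ other indices $j$ with both groups contributes at least
\[
 c\bigl((D-x_j+1)(x_j+1)\bigr)^{k-r}\geq cD^{k-r}\bigl(1+\min(x_j,D-x_j)\bigr)^{k-r}.
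\]
All remaining factors are at least one. Moreover $x_{k+1}\geq|\nu^+|/r$ and $D-x_{k+1}\geq|\nu^-|/r$. The multiplicity is therefore at least
\[
 cD^{k^2-r^2}\bigl(1+\min(|\nu^+|,|\nu^-|)\bigr)^{k-r}.
\]
Since $\sum_i\lambda_i=0$, both $|\mu^+|+|\nu^+|$ and $|\mu^-|+|\nu^-|$ equal $n/2$. So either $|\mu|\geq n/4$, or both $|\nu^\pm|\geq n/4$. The product of the multiplicities is at least $cn^{k^2+k-r}D^{k^2-r^2}$. Finally, $D/3<n\leq2N(\log N)^2$ gives $D^{k^2-r^2}\geq cn^{k^2-r^2-1}$.
\end{proof}

\begin{proposition}[Decay along one ladder]\label{prop:ladder}
Fix $r,\gamma\geq1$. If $w\geq w_1(r,\gamma)$ and $m\geq m_0$, then
\[
 \bigl\|\E[\pi_\lambda(W)\otimes\overline{\pi_\lambda(W')}]\bigr\|_1\leq C|\lambda|^{-\gamma}
\]
for all $\lambda\in\cP_r$ with $0<|\lambda|\leq2N(\log N)^2$.
\end{proposition}
\begin{proof}
If $\sum_i\lambda_i\neq0$, the mean vanishes, since $W$ may be multiplied by a constant phase without changing the joint law. Otherwise put $n=|\lambda|$. Each level of $\cH^{(1)}$ is self-conjugate. By Lemma~\ref{lem:mult}, the representation $V_\lambda\boxtimes\overline{V_\lambda}$ occurs at least $cn^{4k^2+2k-2r-2r^2-2}$ times at level at most $18kn$.

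The trace norm is additive over orthogonal direct sums. Proposition~\ref{prop:trace} therefore bounds the required norm by $Cn^{4+2r+2r^2-2k}$. Choose $k$ so that the exponent is at most $-\gamma$, and put $w_1=w_0(k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay} for $\beta=2$]
Given their permutations, $W$ and $W'$ are independent copies of $U$. Thus $\E[|\varphi_\lambda|^2]$ is the trace of the operator in Proposition~\ref{prop:ladder}.
\end{proof}

\section{The orthogonal class}\label{sec:orth}

Now $\beta=1$ and $D=2dN$. Put
\[
 \rho=\begin{pmatrix}0&I\\ I&0\end{pmatrix},\qquad \vartheta(g)=\rho g^{\sT}\rho g,\qquad Y_i=W_i\oplus I\quad(i=1,2).
\]
Conjugating \eqref{eq:dumbbell} by $Y_1$ gives $\vartheta(Y_2W_0Y_1)$. The group $\{g\in U(D):g^{\sT}\rho g=\rho\}$ is conjugate to $O(D)$. If $g$ is Haar distributed, then $\vartheta(g)$ has COE eigenvalues.

We need three classical facts about the zonal polynomials $P_\lambda$ \cite[VI.10 and VII.3]{Mac}.

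First, $V_{2\lambda}$ has a unit vector $v_\lambda$ fixed by this orthogonal group, and
\begin{equation}\label{eq:spherical}
 \Phi_\lambda(\vartheta(g))=(\dim V_{2\lambda})^{1/2}\langle v_\lambda,\pi_{2\lambda}(g)v_\lambda\rangle .
\end{equation}
As these are spherical functions, $P_\xi P_\zeta$ is a non-negative combination of zonal polynomials. Comparison of leading monomials shows that $P_{\xi+\zeta}$ has coefficient one.

Second,
\[
 \|P_\lambda\|_1^2=\prod_{i<j}\frac{\psi(\lambda_i-\lambda_j+(j-i)/2)}{\psi((j-i)/2)},
 \qquad \psi(x)=\frac{\Gamma(x+1/2)^2}{\Gamma(x)\Gamma(x+1)} .
\]
In this display and the next sentence, $\|\cdot\|_1$ is the COE norm $\|\cdot\|_\beta$, and $\Gamma$ is Euler's function. The digamma function is concave, so $\psi$ is increasing and $\|P_\lambda\|_1\geq1$.

Third, Cauchy's identity reads
\begin{equation}\label{eq:cauchy}
 \det(1-uU)^{-r}=\sum_\xi u^{|\xi|}b_\xi P_\xi(1^{2r})P_\xi(U),\qquad
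 b_\xi=\prod_{s\in\xi}\frac{2a(s)+l(s)+1}{2a(s)+l(s)+2},
\end{equation}
where $a(s)$ and $l(s)$ are arm and leg lengths. If $\xi$ has at most $r$ rows and $|\xi|\leq n$, then $P_\xi(1^{2r})\geq1$ and $b_\xi\geq(2n)^{-r}$.

\begin{lemma}[Cost of an outer ladder]\label{lem:ends}
Let $\lambda\in\cP_r$ and $1\leq n=|\lambda|\leq N(\log N)^2$. Suppose that $d\geq w_0(2r)$ and $m\geq m_0$. Put
\[
 \mathbf v=v_\lambda\otimes\overline{v_\lambda},\qquad
 \sM_i=\E[\pi_{2\lambda}(Y_i)\otimes\overline{\pi_{2\lambda}(Y_i')}] .
\]
Then $\|\sM_1\mathbf v\|^2$ and $\|\sM_2^*\mathbf v\|^2$ are at most $Cn^{16r^2+4r+2}/\dim V_{2\lambda}$.
\end{lemma}
\begin{proof}
Let $(\widetilde W_1,\widetilde W_1')$ be an independent copy of $(W_1,W_1')$. Put $h=\widetilde W_1^{-1}W_1$ and $h'=(\widetilde W_1')^{-1}W_1'$. Note that $\vartheta(h\oplus I)=h\oplus h^{\sT}$. For signatures $\xi,\zeta$, define
\[
 c(\xi,\zeta)=\E\bigl[P_\xi(h\oplus h^{\sT})\,\overline{P_\zeta(h'\oplus h'^{\sT})}\bigr].
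\]
By \eqref{eq:spherical}, this is a positive multiple of
\[
 \bigl\|\E[\pi_{2\xi}(Y_1)\otimes\overline{\pi_{2\zeta}(Y_1')}]\,(v_\xi\otimes\overline{v_\zeta})\bigr\|^2 ,
\]
so it is non-negative. Since $\|P_\lambda\|_\beta\geq1$, we also have $\dim V_{2\lambda}\,\|\sM_1\mathbf v\|^2\leq c(\lambda,\lambda)$.

Take $k=r$ in the definition of $R$. Let $R_n(U)$ be the sum of the coefficients of $u^0,\dots,u^n$ in $R(uU)R(u\overline U)$. This is a real function and a non-negative combination of zonal polynomials.

By \eqref{eq:split}, $\lambda$ is the sum of $\mu^+$, $(\mu^-)^*$, the at most $r$ columns of $\nu^+$, and the duals of the at most $r$ columns of $\nu^-$. The first two occur in the two denominators, by \eqref{eq:cauchy}. Each column occurs in a separate numerator factor, since $e_b=P_{(1^b)}$. Their total degree is $n$. Thus $P_\lambda$ has coefficient at least $(2n)^{-2r}$ in $R_n$, and
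\[
 c(\lambda,\lambda)\leq(2n)^{4r}\,\E\bigl[R_n(h\oplus h^{\sT})R_n(h'\oplus h'^{\sT})\bigr].
\]

The matrix $h\oplus h^{\sT}$ has each eigenvalue of $h$ twice. So the last expectation is the trace of $\sM^*\sM$ for a ladder of width $d$, with $k=2r$, over the subspace where each walk has level at most $n$. As $\|\sM\|\leq1$, it is at most
\[
 \|\sM\ind_{\{\sN\leq2n\}}\|_1\leq Cn^{16r^2+2}
\]
by Proposition~\ref{prop:trace}. The argument for $\sM_2^*$ is the same, with $\sM\sM^*$ in place of $\sM^*\sM$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay} for $\beta=1$]
Put $\sM_0=\E[\pi_{2\lambda}(W_0)\otimes\overline{\pi_{2\lambda}(W_0')}]$. The three ladders are independent. Hence \eqref{eq:spherical} and Lemma~\ref{lem:ends} give
\[
 \E[|\varphi_\lambda|^2]=\dim V_{2\lambda}\,\langle\mathbf v,\sM_2\sM_0\sM_1\mathbf v\rangle
 \leq C|\lambda|^{16r^2+4r+2}\,\|\sM_0\| .
\]
Since $2\lambda\in\cP_{2r}$, we may apply Proposition~\ref{prop:ladder} with width $2d$ and exponent $\gamma+16r^2+4r+2$.
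\end{proof}

\section{Transfer from the circular ensembles}\label{sec:transfer}

\begin{lemma}[Circular cumulants]\label{lem:cum}
Let $\beta\in\{1,2\}$ and $n\geq2$. The joint cumulant $\cum_\beta(p_{t_1},\dots,p_{t_n})$ vanishes unless $\sum_it_i=0$, and
\[
 |\cum_\beta(p_{t_1},\dots,p_{t_n})|\leq C_n\min(D,|t_1|,\dots,|t_n|).
\]
\end{lemma}
\begin{proof}
The first assertion is rotation invariance. The CUE is determinantal and the COE is quaternion determinantal \cite{Dyson}, with translation-invariant kernels. Their Fourier symbols are indexed by $x\in\mathbb Z+(D-1)/2$. For the CUE the symbol is $\mathsf k(x)=\ind_{\{|x|<D/2\}}$. For the COE, after a constant diagonal conjugation, it is
\[
 \mathsf k(x)=\begin{pmatrix}1&x/D\\0&1\end{pmatrix}\quad(|x|<D/2),\qquad
 \mathsf k(x)=\begin{pmatrix}0&0\\-D/x&0\end{pmatrix}\quad(|x|>D/2).
\]
When $\sum_it_i=0$, the cluster expansion \cite{Dyson,Sosh} expresses the cumulant as
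\[
 \sum_{(I_1,\dots,I_l)}\frac{(-1)^{l-1}}l\sum_x
 \operatorname{tr}\bigl[\mathsf k(x)\mathsf k(x+s_1)\cdots\mathsf k(x+s_{l-1})\bigr].
\]
The outer sum is over ordered set partitions of $[n]$, $s_j$ is the sum of the $t_i$ with $i\in I_1\cup\dots\cup I_j$, and $\operatorname{tr}$ is the normalised trace.

A term vanishes unless one of its arguments lies in $(-D/2,D/2)$. This gives the bound $C_nD$. The symbols have uniformly bounded supremum and total variation. Transferring one unit from $t_i$ to another time therefore changes the cumulant by at most $C_n$. The cumulant vanishes when $t_i=0$, since $p_0$ is constant. This gives the bound $C_n|t_i|$.
\end{proof}

Fix $r,\gamma\geq1$, and define
\begin{equation}\label{eq:Xi}
 \Xi_N=\sum_{\lambda\in\cP_{3r},\ 0<|\lambda|\leq rN\log N}|\lambda|^\gamma|\varphi_\lambda(G)| .
\end{equation}
By \eqref{eq:split}, at most $(n+1)^{12r}$ elements of $\cP_{3r}$ have $|\lambda|=n$. Apply Theorem~\ref{thm:decay} with exponent $2(\gamma+12r+2)$. Minkowski's inequality shows that $\E[\Xi_N^2]$ is bounded in $N$ for large bases.

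\begin{proposition}[Transfer estimate]\label{prop:transfer}
Let $F_N$ be a polynomial of degree at most $r$ in the $p_t$, $|t|\leq N\log N$. Then
\[
 |\E_G[F_N]-\E_\beta[F_N]|\leq\varepsilon(F_N)\,\Xi_N
\]
for a deterministic number $\varepsilon(F_N)\leq\|F_N\|_\beta$. Moreover, $\varepsilon(F_N)\to0$ if $\|F_N\|_\beta$ is bounded and $\Cov_\beta(F_N,p_{j_1}\cdots p_{j_l})\to0$ for every fixed list of non-zero integers $j_1,\dots,j_l$.
\end{proposition}
\begin{proof}
Expand $F_N$ by Lemma~\ref{lem:support}. The first assertion holds with
\[
 \varepsilon(F_N)=\max_{\lambda\neq0}|\lambda|^{-1}|\langle\Phi_\lambda,F_N\rangle_\beta| .
\]

For the second, fix $n$. A signature below $\lambda$ in dominance order has no larger value of $|\cdot|$. Hence each $\Phi_\lambda$ with $|\lambda|\leq n$ lies in the span of the finitely many products $p_{j_1}\cdots p_{j_l}$ with non-zero indices and $\sum_i|j_i|\leq n$.

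In the circular ensembles, the fixed traces $p_1,p_2,\dots$ converge with all moments to independent non-degenerate complex Gaussians \cite{DS94,JM}. The Gram matrix of these products thus has an invertible limit. Since $\|\Phi_\lambda\|_\beta=1$, its coefficients are bounded uniformly in $D$. As $\E_\beta[\Phi_\lambda]=0$, the hypothesis gives $\langle\Phi_\lambda,F_N\rangle_\beta\to0$ uniformly for $0<|\lambda|\leq n$. Therefore
\[
 \limsup_N\varepsilon(F_N)\leq n^{-1}\sup_N\|F_N\|_\beta ,
\]
and $n$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Consider a joint $\E_\beta$-cumulant of the $X_i$ and their conjugates. If it contains statistics $X(f)$, expand them by \eqref{eq:linear}. Each contributes a factor $1/D$ and a sum over $O(D)$ times, and the condition $\sum_it_i=0$ removes one of these sums. Lemma~\ref{lem:cum} shows that the cumulant is bounded.

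If it contains only normalised traces, the same lemma and $K_\beta(t)\geq c\min(t,D)$ show that it is bounded. In that case it tends to zero when its order is at least three. Hence $\|X_1\cdots X_r\|_\beta$ is bounded.

Now suppose the cumulant contains at least one $X_i$ and at least one fixed trace $p_j$. Use the bound $C_n|j|$ in Lemma~\ref{lem:cum}. The cumulant is $O(1/D)$ if it contains some $X(f)$, and otherwise is $O(K_\beta(|t|)^{-1/2})$ for a growing time $t$. It tends to zero in both cases. The moment--cumulant formula then verifies the covariance hypothesis of Proposition~\ref{prop:transfer}, which proves the convergence.

The Gaussian conclusion follows from the vanishing of the higher cumulants. The last conclusion is the classical microscopic limit of the circular ensembles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ff}]
For (i), take $r=2$. The preceding proof shows that $\varepsilon(|p_t|^2/K_\beta(t))\to0$ along every sequence of times in $[t_N,N\log N]$. The convergence is therefore uniform in this range. Multiplying by the single variable $\Xi_N$ proves the claim.

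For (ii), use Weyl's character formula. The denominator is the alternant with exponents $\{0,\dots,D-1\}$. Multiplication by $|p_t|^2$ gives one term for each ordered pair $(x,y)$ of exponents, in which $x$ is raised by $t$ and $y$ is lowered by $t$.

The $D$ pairs with $x=y$ each contribute $1$. The $(D-t)_+$ pairs with $y=x+t$ exchange two exponents and each contribute $-1$. Together they give $\min(t,D)$.

Any other non-zero term has $x+t\geq D$ and $y-t<0$. It equals $\pm\chi_\lambda$ for some $\lambda\in\cP_1$, and $\lambda$ determines $(x,y)$. Sorting the exponents gives
\[
 |\lambda|/2=t-(y-x)_+ .
\]
If $y>x$, then $y\leq\min(t,D)-1$ and $x\geq(D-t)_+$, so $|\lambda|/2\geq|t-D|+1$. Thus
\begin{equation}\label{eq:exact}
 K_G(t)-\min(t,D)=\sum_\lambda\pm\varphi_\lambda(G),
\end{equation}
where the sum is over distinct $\lambda\in\cP_1$ with $\min(t,|t-D|+1)\leq|\lambda|/2\leq t$. The result follows from \eqref{eq:Xi} with $r=2$.
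\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lln}]
Let $Y$ be the time average minus one, so that $\E_\beta[Y]=0$. By Lemma~\ref{lem:cum},
\[
 \left|\Cov_\beta\Bigl(\frac{|p_s|^2}{K_\beta(s)},\frac{|p_{s'}|^2}{K_\beta(s')}\Bigr)\right|
 \leq\ind_{\{s=s'\}}+\frac C{\min(D,\max(s,s'))}.
\]
Summing over the window gives $\E_\beta[Y^2]\leq C(M^{-1}+D^{-1})$. The same lemma and Minkowski's inequality show that $\E_\beta[Y^8]$ is bounded. By interpolation, $\E_\beta[Y^4]\to0$.

Apply Proposition~\ref{prop:transfer} to $Y^2$, with $r=4$, and average over the lift:
\[
 \E[Y^2]\leq\E_\beta[Y^2]+\E[\Xi_N]\,(\E_\beta[Y^4])^{1/2}\longrightarrow0. \qedhere
\]
\end{proof}

\section{Conclusions and spectral interpretation}\label{sec:concl}

By Theorem~\ref{thm:moments} with $r=4$, the variance of $|p_t|^2/K_\beta(t)$ tends to one at any single growing time in the stated range. This is the failure of self-averaging pointed out by Prange \cite{Prange}. Theorem~\ref{thm:lln} shows that any growing window removes it, on the ramp, at the Heisenberg time and on the plateau.

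\paragraph{Short orbits at the Heisenberg time.}
The two exceptional times in Theorem~\ref{thm:ff}(ii) are those near which \eqref{eq:exact} contains small signatures. At $t=D$, the pair $(x,y)=(0,D-1)$ contributes $-(K_G(1)-1)$. The shortest orbits thus reappear in the form factor at the Heisenberg time. This is an exact instance of the effect predicted in \cite{AA,BK}.

\paragraph{Time scale and scope.}
The time range covers every fixed multiple of the Heisenberg time. The restrictions are on the model and on the order of the statistics. We treat rings and dumbbells rather than arbitrary bases, and we have not optimised $d_0$ or $m_0$. The required degree increases with $r$, because negative moments of truncated coins are used in Lemma~\ref{lem:partial}. For one fixed base we therefore obtain finitely many moments, and do not assert convergence in law of the traces or of the point process.

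Edge phases are essential to Lemma~\ref{lem:smooth}. The corresponding Heisenberg-time statement for the phase-free Grover walk on undirected lifts, studied in \cite{NS}, is not proved here.

\begingroup\footnotesize
\begin{thebibliography}{99}
\bibitem{AA} A.~V. Andreev and B.~L. Altshuler. Spectral statistics beyond random matrix theory. \emph{Phys. Rev. Lett.} 75 (1995), 902--905.
\bibitem{BG} F.~Barra and P.~Gaspard. On the level spacing distribution in quantum graphs. \emph{J. Stat. Phys.} 101 (2000), 283--319.
\bibitem{BSW} G.~Berkolaiko, H.~Schanz and R.~S. Whitney. Leading off-diagonal correction to the form factor of large graphs. \emph{Phys. Rev. Lett.} 88 (2002), 104101.
\bibitem{BKP} B.~Bertini, P.~Kos and T.~Prosen. Random matrix spectral form factor of dual-unitary quantum circuits. \emph{Comm. Math. Phys.} 387 (2021), 597--620.
\bibitem{BK} E.~B. Bogomolny and J.~P. Keating. Gutzwiller's trace formula and spectral statistics: beyond the diagonal approximation. \emph{Phys. Rev. Lett.} 77 (1996), 1472--1475.
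\bibitem{CES} G.~Cipolloni, L.~Erd\H os and D.~Schr\"oder. On the spectral form factor for random matrices. \emph{Comm. Math. Phys.} 401 (2023), 1665--1700.
\bibitem{CFZ} J.~B. Conrey, D.~W. Farmer and M.~R. Zirnbauer. Howe pairs, supersymmetry, and ratios of random characteristic polynomials for the unitary groups $U_N$. arXiv:math-ph/0511024.
\bibitem{DS81} P.~Diaconis and M.~Shahshahani. Generating a random permutation with random transpositions. \emph{Z. Wahrsch. Verw. Gebiete} 57 (1981), 159--179.
\bibitem{DS94} P.~Diaconis and M.~Shahshahani. On the eigenvalues of random matrices. \emph{J. Appl. Probab.} 31A (1994), 49--62.
\bibitem{Dyson} F.~J. Dyson. Correlations between eigenvalues of a random matrix. \emph{Comm. Math. Phys.} 19 (1970), 235--250.
\bibitem{GA} S.~Gnutzmann and A.~Altland. Spectral correlations of individual quantum graphs. \emph{Phys. Rev. E} 72 (2005), 056215.
\bibitem{HHW} Y.~He, J.~Huang and X.~Wang. Bulk universality of random regular graphs. arXiv:2610.08127.
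\bibitem{HX} J.~Huang and R.~Xu. Local law and eigenvector delocalization for random lifts. arXiv:2610.37463.
\bibitem{Huang} Y.~Huang. Finite-graph-cover-based analysis of factor graphs in classical and quantum information processing systems. arXiv:2412.05942.
\bibitem{JM} T.~Jiang and S.~Matsumoto. Moments of traces of circular beta-ensembles. \emph{Ann. Probab.} 43 (2015), 3279--3336.
\bibitem{Koike} K.~Koike. On the decomposition of tensor products of the representations of the classical groups: by means of the universal characters. \emph{Adv. Math.} 74 (1989), 57--86.
\bibitem{KS} T.~Kottos and U.~Smilansky. Periodic orbit theory and spectral statistics for quantum graphs. \emph{Ann. Physics} 274 (1999), 76--124.
\bibitem{Mac} I.~G. Macdonald. \emph{Symmetric Functions and Hall Polynomials}, second edition. Oxford University Press, 1995.
\bibitem{MO} A.~Maltsev and M.~Osman. Mesoscopic linear statistics for two ensembles of random generalised quantum graphs. arXiv:2607.02356.
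\bibitem{MHBHA} S.~M\"uller, S.~Heusler, P.~Braun, F.~Haake and A.~Altland. Semiclassical foundation of universality in quantum chaos. \emph{Phys. Rev. Lett.} 93 (2004), 014103.
\bibitem{NS} N.~Nagata and R.~Suzuki. Growing-time trace fluctuations and self-averaging form factors of Grover walks on random lifts. arXiv:2610.36320.
\bibitem{OAI} OpenAI. GOE bulk universality for fixed-degree random regular graphs. Preprint, github.com/openai/math, 2026.
\bibitem{PW} Z.~Pluha\v r and H.~A. Weidenm\"uller. Universal quantum graphs. \emph{Phys. Rev. Lett.} 112 (2014), 144102.
\bibitem{Porod} U.~Porod. The cut-off phenomenon for random reflections. \emph{Ann. Probab.} 24 (1996), 74--96.
\bibitem{Prange} R.~E. Prange. The spectral form factor is not self-averaging. \emph{Phys. Rev. Lett.} 78 (1997), 2280--2283.
\bibitem{RS} F.~Ricci and E.~M. Stein. Harmonic analysis on nilpotent groups and singular integrals. II. \emph{J. Funct. Anal.} 78 (1988), 56--84.
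\bibitem{ST} S.~Severini and G.~Tanner. Regular quantum graphs. \emph{J. Phys. A} 37 (2004), 6675--6686.
\bibitem{SR} M.~Sieber and K.~Richter. Correlations between periodic orbits and their r\^ole in spectral statistics. \emph{Phys. Scripta} T90 (2001), 128--133.
\bibitem{Sosh} A.~Soshnikov. The central limit theorem for local linear statistics in classical compact groups and related combinatorial identities. \emph{Ann. Probab.} 28 (2000), 1353--1370.
\bibitem{Tanner} G.~Tanner. Unitary-stochastic matrix ensembles and spectral statistics. \emph{J. Phys. A} 34 (2001), 8485--8500.
\end{thebibliography}
\endgroup
\end{document}
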